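\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\def\T{\mathbb T}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\E{\mathbb E}\def\PP{\mathbb P}\def\BB{\mathbb B}
\def\cL{\mathcal L}\def\cZ{\mathcal Z}\def\cV{\mathcal V}\def\cB{\mathcal B}
\def\cM{\mathcal M}\def\cD{\mathcal D}\def\cG{\mathcal G}
\def\h{{\rm h}}\def\vv{{\rm v}}\def\pa{\partial}\def\na{\nabla}\def\ep{\varepsilon}
\def\dive{\mathop{\rm div}\nolimits}

\begin{document}

\title[Smoothing and ergodicity with anisotropic viscosity]{SMOOTHING AND ERGODICITY FOR THE STOCHASTIC 2D NAVIER-STOKES EQUATIONS WITH ANISOTROPIC VISCOSITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2D Navier-Stokes equations on a torus, with horizontal viscosity only and an additive white noise acting on as few as four Fourier modes. We prove that every initial datum in $L^2$ generates a global martingale solution which is $C^\infty$ in both space variables for all positive times. If the torus is long enough, we prove that there is a unique invariant measure and that mixing is faster than any power of time, although all shear flows are undamped. On short tori an invariant measure may fail to exist.
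\end{abstract}

\maketitle

\section{Introduction}

Two facts are basic for the 2D Navier-Stokes system on a torus with smooth additive noise. Every velocity of finite energy generates a solution which is smooth for positive times. There is also an invariant measure, which is unique as soon as four suitable modes are forced \cite{HM}. Both facts rest on the coercivity of the Laplacian.

In geophysical models the vertical viscosity is much smaller than the horizontal one \cite{CDGG}. Neglecting it gives
\begin{equation}\label{eq}
\left\{\begin{aligned}
&du+(u\cdot\na u-\pa_1^2u+\na p)\,dt=d\zeta,\\
&\dive u=0,\qquad u|_{t=0}=u_0,
\end{aligned}\right.
\end{equation}
which we consider on $\T^2_L=\R/2\pi L\Z\times\R/2\pi\Z$. Here $\zeta$ is a Brownian motion on finitely many Fourier modes. If $\zeta=0$, every shear flow $(U(x_2),0)$ is a steady state, so the equation neither smooths nor damps its data.

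Liang, Zhang and Zhu \cite{LZZ} proved global well-posedness, with or without noise, when $u_0$ and $\pa_2u_0$ belong to $L^2$. They pointed out that the energy estimate alone gives no compactness. Cao and Guo \cite{CG} treated a channel. On $\R^2$, Demmel and Wiedemann \cite{DW} proved the energy equality and weak-strong uniqueness for deterministic solutions of finite energy; see also \cite{Li2}. None of these works produces vertical regularity.

As for large times, Liang \cite{Li1} proved uniqueness of the invariant measure on $\R^2$ after adding a large linear damping. Sun, Yu and Liu \cite{SYL} discuss the obstructions caused by shear flows on the torus. They also quote an ergodicity result of Sun, Qiu and Tang, whose hypotheses we have not compared with ours; by Theorem \ref{thm3} below, no such result can hold on the whole phase space for every torus and every noise. For finite dimensional systems with undamped modes, stationary measures were constructed in \cite{BL,BBCL}.

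We show that the noise, acting through the nonlinearity, restores both basic facts for \eqref{eq}. Section 2 contains notation and the theory for data of finite enstrophy. Section 3 deals with smoothing and Section 4 with ergodicity.

\textbf{Main results on smoothing}: On any torus, all Sobolev norms at a positive time are bounded in probability in terms of $\|u_0\|_{L^2}$ alone. Hence every datum of finite energy has a global solution which is smooth for $t>0$ (Theorem \ref{thm1}). The mechanism is hypoelliptic, as in \cite{Hor,Bou,BCZ}: the bracket of $\pa_1$ with $\pa_t+u\cdot\na$ has vertical component $\pa_1u^2$. The difficulty is that $u$ is the unknown and has only finite energy. We prove that the noise prevents $u^2$ from being constant on horizontal segments, simultaneously at all heights. A two-point identity turns this into a subelliptic estimate, and an argument of Nash type \cite{Nash} then bounds the enstrophy.

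\textbf{Main results on ergodicity}: If $L$ exceeds an absolute constant, \eqref{eq} has a unique invariant measure, which attracts faster than any power of time (Theorem \ref{thm2}). Some restriction on $L$ is necessary (Theorem \ref{thm3}). As in \cite{BL}, the energy is controlled through the instability of the undamped states, which here form an infinite dimensional space. We use the long wave expansion of the Rayleigh equation, in the tradition of \cite{DH}; see \cite{CDMV} for viscous periodic shear flows. The mixing argument combines the subelliptic estimate with ideas from \cite{AS,GHM,HM,KNS,KS,MP}.

We do not prove uniqueness for data which are only in $L^2$, and we do not determine the best restriction on $L$. Our estimates degenerate as the noise vanishes, so they do not give existence for the unforced equation.

\section{Preliminaries}

\subsection{Function spaces}
Write $\T^2_L=\T_\h\times\T_\vv$, with normalized measures, and $\kappa=1/L$. The $L^2$ norm is $\|\cdot\|$, and $H^{s,s'}$ is the space with $s$ horizontal and $s'$ vertical derivatives in $L^2$. Let $H$ be the space of divergence free $L^2$ fields of mean zero, $\mathbf P$ the projection onto $H$, and $V=H\cap H^1$. We put $\omega=\pa_1u^2-\pa_2u^1$ and $\|u\|_V=\|\omega\|$. For a time interval $I$ let
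$$\|f\|_{E^n(I)}=\|f\|_{L^\infty(I;H^n)}+\|\pa_1f\|_{L^2(I;H^n)},\qquad E=E^0.$$
Unless stated otherwise $I=[0,1]$. Constants $c,C$ and exponents $N$ may depend on $L$ and on the noise, and may change from line to line.

The one dimensional Agmon inequality gives
\begin{equation}\label{agmon}
\|f\|^2_{L^2_\vv(L^\infty_\h)}\lesssim\|f\|\|f\|_{H^{1,0}},\qquad
\|f\|^2_{L^2_\h(L^\infty_\vv)}\lesssim\|f\|\|f\|_{H^{0,1}}.
\end{equation}
These norms dominate those of $L^\infty_\h(L^2_\vv)$ and $L^\infty_\vv(L^2_\h)$ respectively. Hence
\begin{equation}\label{prod}
\|fg\|_{H^{-1,0}}\lesssim\|fg\|_{L^2_\vv(L^1_\h)}\lesssim\|f\|\|g\|^{1/2}\|g\|_{H^{0,1}}^{1/2}.
\end{equation}
We write $v=u^2$, $D=\|\pa_1\omega\|$ and $u=(U(x_2),0)+\tilde u$, where $\tilde u$ has zero horizontal mean. Since $\pa_2v=-\pa_1u^1$,
\begin{equation}\label{tilde}
\|v\|_{H^1}\lesssim\|u\|_{H^{1,0}},\qquad \|v\|_{H^2}+\|\tilde u\|_{H^1}+\|\tilde u\|_{L^\infty}\lesssim D.
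\end{equation}

\subsection{The noise}
For $k\in(\kappa\Z\times\Z)\setminus\{0\}$ let $e_k=\sqrt2\,k^\perp|k|^{-1}\cos(k\cdot x)$ if the first nonzero coordinate of $k$ is positive, and let $e_k$ be the same field with a sine otherwise. These fields form an orthonormal basis of $H$. We take
$$\zeta(t)=\sum_{k\in\cZ}q_k\beta_k(t)e_k,\qquad \xi=\mathop{\rm curl}\zeta,$$
where $\cZ=-\cZ$ is finite, $q_k=q_{-k}>0$, and the $\beta_k$ are independent Brownian motions. We use two conditions.
\begin{itemize}
\item[(H1)] $|k_1|$ takes at least two different nonzero values on $\cZ$.
\item[(H2)] $\cZ$ contains $(\kappa,0)$, and it contains $(j\kappa,1)$ for some $j\in\Z$.
\end{itemize}
Both hold for $\cZ=\{\pm(\kappa,0),\pm(2\kappa,1)\}$.

\subsection{Solutions of finite enstrophy}
Set
$$\cL_uf=\pa_tf+\dive(uf)-\pa_1^2f,\qquad B(u,w)=\mathbf P(u\cdot\na w+w\cdot\na u).$$
If $u$ solves \eqref{eq}, then $\varpi=\omega-\xi$ satisfies
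\begin{equation}\label{vort}
\cL_u\varpi=\pa_1^2\xi-u\cdot\na\xi.
\end{equation}
For convolution in $x_2$ with a Schwartz kernel $\mathsf k$ we have
\begin{equation}\label{comm}
\mathsf k*\pa_2(vf)-v\,\pa_2\mathsf k*f=\int_\R\mathsf k'(r)\bigl(v(x_2-r)-v(x_2)\bigr)f(x_2-r)\,dr.
\end{equation}

\begin{lem}\label{lin}
Let $I=[t_1,t_2]$ and let $u\in E^1(I)$ be divergence free. Given $f(t_1)\in L^2$ and $F\in L^2(I;H^{-1,0})$, the equation $\cL_uf=F$ has a unique solution in $E(I)$. It is continuous in $L^2$, and $\frac12\frac d{dt}\|f\|^2+\|\pa_1f\|^2=\langle F,f\rangle$. If $u\in E^n(I)$, $n\ge1$, then
\begin{equation}\label{high}
\|f\|_{E^n(I)}+\sum_{|\alpha|\le n}\|\cL_u\pa^\alpha f\|_{L^2(I;H^{-1,0})}\le C\bigl(\|f(t_1)\|_{H^n}+\|F\|_{L^2(I;H^n)}\bigr),
\end{equation}
where $C$ depends on $n$ and on upper bounds for $|I|$ and $\|u\|_{E^n(I)}$.
\end{lem}
\begin{proof}
Existence follows from Fourier-Galerkin approximation. For the energy identity we regularize as in \cite{DL}. If $\mathsf k$ is a mollifier of width $\ep$, the $H^{-1,0}$ norm of \eqref{comm} is at most $C\|\pa_2v\|_{L^\infty_\vv(L^2_\h)}\|f\|\le CD\|f\|$. By density and dominated convergence, \eqref{comm} tends to $f\pa_2v$ in $L^2(I;H^{-1,0})$. As $u^1\in L^2(I;L^\infty)$, we get $\cL_u(\mathsf k*f)\to F$ in that space. This gives continuity, the energy identity and uniqueness.

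For $|\alpha|=1$, \eqref{prod} and \eqref{tilde} yield
$$\|[\pa^\alpha,u\cdot\na]f\|_{H^{-1,0}}\lesssim\|u\|_{H^1}\|f\|_{H^1}^{1/2}\|\pa_1f\|_{H^1}^{1/2}+D\|f\|_{H^1}.$$
For $n\ge2$ and $|\alpha|\le n$, each term of the commutator has one factor with at most $n$ derivatives and one with at most $n-1$. So \eqref{prod} bounds it by $C\|u\|_{H^n}\|f\|_{H^n}$. Gronwall's inequality for the Galerkin approximations gives \eqref{high}.
\end{proof}

\begin{lem}\label{wp}
Let $u_0\in V$ and let $\beta$ be any continuous path with $\beta(0)=0$.

{\rm(i)} On each $I=[0,T]$, \eqref{eq} has a unique solution in $C(I;V)\cap E^1(I)$. For $n\ge1$, its norm in $E^n(I)$ is bounded in terms of $T$, $\|u_0\|_{H^n}$ and $\sup_I|\beta|$. The solution map is continuous from $(H\cap C^\infty)\times C(I)$ to $C(I;C^\infty)$.

{\rm(ii)} Let $u'$ be the solution with datum $u_0'\in V$ and path $\beta+h$, where $\dot h\in L^2$. Put $w=u'-u$ and $\Lambda=\exp(C+C\|u\|_{E^1}^{4/3})$. For $0\le t\le1$,
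\begin{gather}
\|w\|_{E([t,1])}\le\Lambda\bigl(\|w(t)\|+\|\dot h\|_{L^2(t,1)}\bigr),\label{lip}\\
\|\cL_uw\|_{L^2(0,1;H^{-1,0})}\lesssim(\|u\|_{E^1}+\|u'\|_{E^1})\|w\|_E+\|\dot h\|_{L^2}.\label{Lw}
\end{gather}
For $w(0)\in H$, the linearized equation
\begin{equation}\label{linz}
\pa_tw+B(u,w)=\pa_1^2w+\sum_kq_k\dot h_ke_k
\end{equation}
has a unique solution in $E$, which also satisfies \eqref{lip}.
\end{lem}
\begin{proof}
The $L^2$ estimate for \eqref{vort} bounds the Galerkin approximations in $E^1$, which gives existence. Lemma \ref{lin}, applied to \eqref{vort}, gives continuity in $V$ and, by induction, the higher bounds. As in the proof of \cite[Theorem 3.1]{LZZ}, \eqref{agmon} and $\dive w=0$ give
$$|(w\cdot\na u,w)|\lesssim\|u\|_{H^{1,1}}\|w\|^{3/2}\|w\|_{H^{1,0}}^{1/2}.$$
This proves \eqref{lip} and uniqueness. The same estimate for $(u'-\zeta')-(u-\zeta)$ gives continuous dependence in $L^2$ for uniformly close paths, and interpolation completes (i).

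Since $\dive(u\cdot\na w)=\dive(w\cdot\na u)$, we have
$$\cL_uw=(1-\mathbf P)(w\cdot\na u)-\mathbf P(w\cdot\na u')+\sum_kq_k\dot h_ke_k.$$
By \eqref{prod}, $\|w\cdot\na u\|_{H^{-1,0}}\lesssim\|w\|\|\pa_1u\|_{H^1}+\|w\|_{H^{1,0}}\|u\|_{H^1}$, whence \eqref{Lw}. With $u'=u$, this bound and Lemma \ref{lin} justify the energy estimate for \eqref{linz}.
\end{proof}

For Brownian $\beta$ the solutions form a Markov process on $V$, with semigroup $P_t$. It\^o's formula gives
\begin{align}
\|u(t)\|^2+2\int_0^t\|\pa_1u\|^2ds&=\|u_0\|^2+t\sum q_k^2+2\int_0^t(u,d\zeta),\label{en}\\
\|\omega(t)\|^2+2\int_0^tD^2ds&=\|\omega_0\|^2+t\sum q_k^2|k|^2+2\int_0^t(\omega,d\xi).\label{ens}
\end{align}
In particular $\E\|u\|_E^2\lesssim1+\|u_0\|^2$. The exponential martingale inequality, applied to the equation for $e^{-t}\|\omega\|^2$, gives
\begin{equation}\label{exp}
\PP\bigl(\|u\|_{E^1}^2\ge C(1+\|u_0\|_V^2+r)\bigr)\le e^{-r},\qquad r>0.
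\end{equation}
Thus all moments of $\Lambda$ are bounded for $u_0$ in $\BB_R=\{\|u\|_V\le R\}$.

\section{Smoothing}

\begin{thm}\label{thm1}
Let $L>0$ and assume {\rm(H1)}.

{\rm(i)} For all $R>0$, $m\ge1$ and $t_0\in(0,1]$,
$$\lim_{K\to\infty}\ \sup_{u_0\in V,\ \|u_0\|_{L^2}\le R}\ \PP\Bigl(\sup_{t_0\le t\le1}\|u(t)\|_{H^m}>K\Bigr)=0.$$

{\rm(ii)} For every $u_0\in H$ there are a stochastic basis, Brownian motions $\beta_k$ and an adapted solution of \eqref{eq} which satisfies \eqref{en} and
$$u\in C([0,\infty);H)\cap C\bigl((0,\infty);C^\infty(\T_L^2)\bigr)\quad\hbox{almost surely}.$$
\end{thm}

\begin{Remark}\rm
The mean zero solutions of \cite{LZZ} belong to $V$ at almost every time. For our noise they are therefore smooth for $t>0$.
\end{Remark}

Until the proof of (ii) we take $u_0\in V$, but no constant depends on $u_0$. For $M\ge2$ let
$$\Omega_M=\{\|u\|_E+\|\beta\|_{C^{1/4}([0,1])}<M\}.$$
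Let $J=(-1,1)$, $0<\delta\le\min(1,L)$ and $z\in\T_\h$. Write $Tf(r)=f(t,z+\delta r,x_2)$ for $r\in J$, and let $\bar v$ be the average of $Tv$ over $J$. We measure the horizontal oscillation of $v$ by
$$O_\delta(t,z,x_2)=\|Tv-\bar v\|_{L^2(J)},\qquad K_\delta=\int_0^1\!\int_{\T_\h}\sup_{x_2}O_\delta^{-1/27}\,dz\,dt.$$

\begin{lem}\label{nd}
Under {\rm(H1)}, $\E[1_{\Omega_M}K_\delta]\le C(M/\delta)^N$.
\end{lem}
\begin{proof}
Fix $z$. Let $\tau\le1$ be the first time at which $\|u\|_{E([0,t])}\ge M$, with $\tau=1$ if there is none. We work on $[0,\tau)$.

(1) The drift. Computing the Leray projection gives
\begin{gather*}
dv=\bigl(\pa_1(u^1v)+F_0\bigr)dt+d\zeta^2,\\
F_0=\pa_1^2v-2\pa_1^3\Delta^{-1}(u^1v)-\pa_1^2\pa_2\Delta^{-1}\bigl(|v|^2-|u^1|^2\bigr).
\end{gather*}
For $k_1\ne0$, the Green function $G$ of $k_1^2-\pa_2^2$ on $\T_\vv$ satisfies $|k_1G|+|G'|\lesssim1$. Also $v=\Delta^{-1}\pa_1(\pa_1v-\pa_2u^1)$. So the horizontal Fourier coefficients of $F_0$ are bounded by $CM^2|k_1|^3$, and $\|F_0\|_{H^{-4}(\T_\h)}\lesssim M^2$ uniformly in $t$ and $x_2$.

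Let $b(t,x_2)=\pa_rTv$, regarded as an element of $H^{-5}(J)$. By incompressibility,
$$\pa_1(u^1v)=\pa_1\bigl(u^1(v-\bar v)\bigr)-\bar v\,\pa_2v.$$
Interpolating $L^2(J)$ between $H^{-4}(J)$ and $H^{1/2}(J)$, modulo constants, gives $O_\delta\lesssim\|b\|_{H^{-5}}^{1/9}\|Tv\|_{H^{1/2}}^{8/9}$. Therefore
\begin{equation}\label{beq}
\begin{gathered}
db=(F-\bar v\,\pa_2b)\,dt+d(\pa_rT\zeta^2),\\
\|F\|_{H^{-5}}\lesssim\delta^{-N}\bigl(M^2+F_1\|b\|_{H^{-5}}^{1/9}\bigr),
\end{gathered}
\end{equation}
where $F_1=\|u^1\|_{L^2_\h}(1+\|v\|_{H^{1/2}(\T_\h)})$. By the trace theorem and \eqref{tilde}, the norm of $F_1$ in $L^2(dt\,dx_2)$ is at most $CM^2$. The norms of $\pa_2\bar v$ and $\|\pa_2b\|_{H^{-5}}$ in that space are at most $CM\delta^{-N}$.

(2) The noise. Since $q_k=q_{-k}$, for each fixed $x_2$ we can write
$$\pa_rT\zeta^2=\sum_lc_l\delta\bigl(W_l\cos(l\delta r)+W_l'\sin(l\delta r)\bigr).$$
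Here $l$ runs over the nonzero values of $|k_1|$ on $\cZ$, the $c_l>0$ are constants, and $W_l,W_l'$ are independent standard Brownian motions. By (H1) there are $n\ge4$ vectors $c_l\delta\cos(l\delta r)$, $c_l\delta\sin(l\delta r)$. Their Gram determinant in $H^{-5}(J)$ is real analytic in $\delta\in\R$ and positive for $\delta>0$, hence at least $c\delta^N$. So $H^{-5}(J)$ has a Hilbert norm $|\cdot|$, equivalent to the usual one up to factors $C\delta^{-N}$, in which these vectors are orthonormal. This norm does not depend on $x_2$.

(3) A negative moment. Let $\gamma=2/9$ and $\rho=(\ep^2+|b|^2)^{1/2}$. The It\^o correction for $\rho^{-\gamma}$ is at most
$$-\tfrac\gamma2(n-2-\gamma)\rho^{-2-\gamma}\le-\tfrac\gamma2\rho^{-2-\gamma}.$$
Apply It\^o's formula to $t^2\rho^{-\gamma}$ for almost every $x_2$, and integrate in $x_2$. We integrate the transport term by parts and drop the nonnegative terminal value. By \eqref{beq},
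\begin{multline*}
\frac\gamma2\,\E\int_0^\tau\!\!\int t^2\rho^{-2-\gamma}\le\E\int_0^\tau\!\!\int\Bigl(2t\rho^{-\gamma}+t^2|\pa_2\bar v|\rho^{-\gamma}\\
+C\delta^{-N}t^2\bigl(M^2\rho^{-1-\gamma}+F_1\rho^{-1-\gamma/2}\bigr)\Bigr).
\end{multline*}
Young's inequality absorbs all the powers of $\rho$ on the right. Hence the left side is at most $C(M/\delta)^N$, uniformly in $\ep$. Next, $W^{1,1}(\T_\vv)\subset L^\infty$ gives
$$t\sup_{x_2}\rho^{-\gamma/2}\lesssim\int\bigl(1+t^2\rho^{-2-\gamma}+|\pa_2b|^2\bigr)dx_2.$$
Let $\ep\to0$ and use $|b|\lesssim\delta^{-N}O_\delta$. With $X=\sup_{x_2}O_\delta^{-1/9}$ we obtain $\E\int_0^\tau tX\,dt\le C(M/\delta)^N$. Since $X^{1/3}\le tX+t^{-1/2}$, the lemma follows on integrating in $z$.
\end{proof}

Apply Markov's inequality for every dyadic $\delta$. After increasing $C$ and $N$, we get an event $\Omega_M'\subset\Omega_M$ such that
\begin{equation}\label{good}
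\PP(\Omega_M\setminus\Omega_M')\le1/M,\qquad K_\delta\le C(M/\delta)^N\ \hbox{ on $\Omega_M'$ for all dyadic }\delta.
\end{equation}
Note that $\PP(\Omega_M')\to1$ as $M/(1+\|u_0\|)\to\infty$.

\begin{lem}[Subelliptic estimate]\label{sub}
There is $s_0>0$, independent of $M$, such that on $\Omega_M'$, for all intervals $I\subset[0,1]$ and all $f\in E(I)$,
$$\|f\|_{L^2(I;H^{s_0})}\le CM^N\bigl(\|f\|_{E(I)}+\|\cL_uf\|_{L^2(I;H^{-1,0})}\bigr).$$
\end{lem}
\begin{proof}
Normalize the last bracket to be $1$. Let $g$ be the vertical Littlewood-Paley block of $f$ at frequency $\lambda\ge1$, and let $h=\lambda\pa_2^{-1}g$. It suffices to prove $\|g\|_{L^2(I;L^2)}\le CM^N\lambda^{-c}$ for some $c>0$.

(1) Equations for $g$ and $h$. Both have the form $\mathsf k*f$, with $\mathsf k=\lambda\mathsf k_0(\lambda\,\cdot)$ and $\mathsf k_0$ a real Schwartz function. So both are bounded in $E(I)$. Moreover $(\pa_t+v\pa_2)\mathsf k*f$ equals
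$$\mathsf k*(\cL_uf+\pa_1^2f)-\pa_1\mathsf k*(u^1f)$$
minus the commutator \eqref{comm}. We have
\begin{gather*}
\|\mathsf k*(u^1f)\|\lesssim\lambda^{1/2}\|u^1\|_{L^2_\vv(L^\infty_\h)}\|f\|,\\
\|v(x_2-r)-v(x_2)\|_{L^2_\h}\lesssim|r|^{1/2}\|\pa_1u\|.
\end{gather*}
Hence $G_1=(\pa_t+v\pa_2)g$ and $G_2=(\pa_t+v\pa_2)h$ satisfy
\begin{equation}\label{G}
\|G_i\|_{L^2(I;H^{-1,0})}\lesssim M\lambda^{1/2}.
\end{equation}

(2) A two-point identity. Let a prime denote evaluation at $(t,x_1',x_2)$, and put $a=v'-v$. Since $\pa_2h=\lambda g$,
\begin{equation}\label{two}
\lambda\,a\,gg'=G_1h'+gG_2'-(\pa_t+v\pa_2)(gh').
\end{equation}
Fix a smooth probability density $\varphi$, supported in $(-2,2)$ and positive on $[-1,1]$. Let $\nu$ be the probability measure in $(x_1,x_1')$ under which $(x_1-z)/\delta$ and $(x_1'-z)/\delta$ are independent with density $\varphi$. Write $|a|_\nu$ for the norm in $L^2(\nu)$. Then $|a|_\nu\gtrsim O_\delta$.

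Reflect $v$ across $t=0$ and $t=1$, and let $v^\eta$ be its mollification in $(t,x)$ at scale $\eta$. The norm of $v$ in $L^2(H^1)\cap C^{1/4}(H^{-3})$ is at most $CM^2$. Interpolation and \eqref{agmon} give
\begin{equation}\label{moll}
\|v-v^\eta\|_{L^2(0,1;L^\infty_\vv(L^2_\h))}\lesssim M^2\eta^{1/32}.
\end{equation}
Put $a^\eta=(v^\eta)'-v^\eta$ and $\chi=a^\eta/(|a^\eta|_\nu^2+\ep^2)$, where $\ep,\eta\in(0,1]$. The $C^1$ norm of $\chi$ is at most $C(M/\delta\ep\eta)^N$. Multiply \eqref{two} by $\chi$ and integrate the last term by parts in $t$ and $x_2$. We use \eqref{G} for the first two terms, and $\|h\|_{L^\infty_\vv(L^2_\h)}\lesssim\lambda^{1/2}$ for the term containing $\pa_2(v\chi)$. This gives
\begin{equation}\label{osc}
\Bigl|\int_I\!\iint\chi a\,gg'\,d\nu\,dx_2\,dt\Bigr|\le C\Bigl(\frac M{\delta\ep\eta}\Bigr)^N\lambda^{-1/2}.
\end{equation}

(3) Conclusion. The map $a\mapsto a^2/(|a|_\nu^2+\ep^2)$ is $C/\ep$-Lipschitz from $L^2(\nu)$ to $L^1(\nu)$, and $|\chi|_\nu\le1/\ep$. So, up to an error $C|a-a^\eta|_\nu/\ep$ in $L^1(\nu)$, the weight $\chi a$ is a nonnegative function of integral $1-\ep^2/(|a|_\nu^2+\ep^2)$. On the support of $\nu$, the product $gg'$ differs from $\int g^2d\nu$ by at most $C\delta^{1/2}\|g\|^2_{H^1(\T_\h)}$. Thus, for fixed $(t,z,x_2)$,
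\begin{multline*}
\int g^2d\nu\le\int\chi a\,gg'\,d\nu+C\delta^{1/2}\|g\|_{H^1(\T_\h)}^2\\
+C\Bigl(\frac{\|v-v^\eta\|_{L^2_\h}}{\ep\delta^{1/2}}+\Bigl(\frac\ep{O_\delta}\Bigr)^{1/54}\Bigr)\|g\|_{L^\infty_\h}^2.
\end{multline*}
Integrate in $(t,z,x_2)$. By \eqref{agmon}, $g$ is bounded in $L^4(I;L^2_\vv(L^\infty_\h))$. Hence \eqref{good}, \eqref{moll} and \eqref{osc} give
$$\|g\|^2_{L^2(I;L^2)}\lesssim\delta^{1/2}+(M/\delta)^N\bigl(\ep^{1/54}+\ep^{-1}\eta^{1/32}+(\ep\eta)^{-N}\lambda^{-1/2}\bigr).$$
Take $\ep$ to be a large power of $\delta$, then $\eta$ a larger power, and finally $\delta$ dyadic and comparable to a small negative power of $\lambda$. The right side is then at most $CM^N\delta^{1/2}$.
\end{proof}

\begin{lem}\label{nash}
On $\Omega_M'$ we have $\|u(t)\|_V\le C(M/t)^N$ for $0<t\le1$.
\end{lem}
\begin{proof}
The right side of \eqref{vort} has $L^2$ norm at most $C_1M^2$. By Lemma \ref{lin}, the function $y(t)=\|\varpi(t)\|+C_1M^2(2-t)$ is nonincreasing and $\|\varpi\|_{E([t/2,t])}\lesssim y(t/2)$. Since $\|\varpi\|_{H^{-1}}\lesssim M$, interpolation gives $\|\varpi\|^{1+s_0}\lesssim M^{s_0}\|\varpi\|_{H^{s_0}}$. Lemma \ref{sub} on $[t/2,t]$ now yields
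$$t^{1/2}y(t)^{1+s_0}\le CM^Ny(t/2).$$
The number $y^*=\sup_{0<t\le1}t^{1/(2s_0)}y(t)$ is finite, because $u_0\in V$. It satisfies $(y^*)^{1+s_0}\le CM^Ny^*$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
(i) We show by induction on $n$ that, on $\Omega_M'$, the norm of $u$ in $E^n([t_0,1])$ is bounded in terms of $M$, $n$ and $t_0$, for every $t_0\in(0,1)$. For $n=1$ this follows from Lemmas \ref{nash} and \ref{wp}.

Assume it for $n$, and let $I=[t_1,1]$ with $t_1\ge t_0/2$. By Lemmas \ref{lin} and \ref{sub}, the solution operator $(f(t_1),\cL_uf)\mapsto f$ is bounded from $H^\sigma\times L^2(I;H^\sigma)$ to $L^2(I;H^{\sigma+s_0})$ for $\sigma=0$ and $\sigma=n$. By interpolation this holds for all $\sigma\in[0,n]$. The right side of \eqref{vort} is bounded in $H^n$. So a bound for $\varpi(t_1)$ in $H^\sigma$ gives a bound in $H^{\sigma+s_0}$ at some time of any prescribed subinterval of $I$. After finitely many steps, $\varpi$ is bounded in $H^n$ at some time before $t_0$. Then \eqref{high} bounds $u$ in $E^{n+1}([t_0,1])$.

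(ii) Take $u_0^n\in V$ converging to $u_0$ in $H$. On bounded intervals the solutions $u^n$ are bounded in probability in $E$, and so are the Lipschitz norms of $u^n-\zeta$ in $H^{-3}$. By (i) and Lemma \ref{wp}, their laws are tight in
$$C([0,\infty);H^{-3})\cap C((0,\infty);C^\infty).$$
By Skorokhod's theorem we may assume that a subsequence of $(u^n,\beta)$ converges almost surely. The limit $\beta$ is a Brownian motion for the filtration generated by the limit $(u,\beta)$. The field $u$ solves \eqref{eq} for $t>0$, belongs to $E$, and tends weakly to $u_0$ as $t\to0$.

The pathwise energy estimate gives $\|u^n(t)-\zeta(t)\|^2\le\|u^n_0\|^2+Ct$ for $t\le1$, where $C$ depends only on $\sup_n\|u_0^n\|$ and $\sup_{[0,1]}|\beta|$. This passes to the limit, so $u(t)\to u_0$ strongly. Finally, write \eqref{en} on $[s,t]$ and let $s\to0$.
\end{proof}

\section{Ergodicity}

\subsection{Main theorems}

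\begin{thm}\label{thm2}
There is an absolute constant $L_0>1$ with the following property. If $L\ge L_0$ and {\rm(H1)}, {\rm(H2)} hold, then \eqref{eq} has a unique invariant probability measure $\mu$ on $V$. It is carried by $C^\infty$, and $\|u\|_V$ has all moments under $\mu$. For every $p$ there are $C_p,N_p$ such that
\begin{equation}\label{mix}
\Bigl|P_tf(u_0)-\int f\,d\mu\Bigr|\le C_p(1+\|u_0\|_V)^{N_p}\,t^{-p}
\end{equation}
for all $u_0\in V$, $t\ge1$ and $1$-Lipschitz $f:H\to[-1,1]$. The law of every solution given by Theorem \ref{thm1}{\rm(ii)} converges weakly to $\mu$ on $H$.
\end{thm}

\begin{thm}\label{thm3}
There is no invariant probability measure on $V$ in either of the following cases:
\begin{itemize}
\item[(i)] $\Sigma:=\sum_{k\in\cZ}q_k^2(\kappa^2-|k|^2)>0$;
\item[(ii)] $L=1$ and $\cZ=\{\pm(1,0),\pm(0,1)\}$.
\end{itemize}
\end{thm}

\begin{Remark}\rm
Force the modes $\pm(\kappa,0)$, $\pm(2\kappa,0)$, $\pm(0,1)$ with amplitudes $1,1,2$. Then (H1) and (H2) hold, and $\Sigma=2\kappa^2-8$. So there is exactly one invariant measure for $L\ge L_0$ and none for $L<1/2$. Since $L_0$ does not depend on the $q_k$, rescaling gives Theorem \ref{thm2} for every positive horizontal viscosity.
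\end{Remark}

Until Section \ref{last} we assume (H1) and (H2).

\subsection{Instability of shear flows}
In this subsection a prime means $\pa_2$, and a bar is the mean over $\T_\vv$.

\begin{lem}\label{ray}
There are absolute constants $L_0>1$, $\eta_0>0$ and $C$ such that the following holds for $L\ge L_0$. Let $Y_0\in L^2(\T_\vv)$ be real, with mean $0$ and norm $1$. Then there is a circle $\Gamma=\{|c-i|=r\}$, $\frac14\le r\le\frac12$, such that for $c\in\Gamma$ and real $Y$ of mean $0$ with $\|Y-Y_0\|\le\eta_0$, the equation
\begin{equation}\label{Req}
\bigl((Y-c)^2F'\bigr)'=\kappa^2\bigl((Y-c)^2F-1\bigr)
\end{equation}
has a solution $F_c[Y]\in H^1(\T_\vv)$. It has norm at most $C$, it is $C$-Lipschitz in $(c,Y)\in\Gamma\times L^2$, and
\begin{equation}\label{res}
\Bigl|\frac1{2\pi i}\oint_\Gamma\overline{F_c[Y_0]}\,dc\Bigr|\ge\frac14.
\end{equation}
\end{lem}
\begin{proof}
Probability measures $\pi$ on $\R$ with second moment at most $1$ form a weakly compact set. The functions $\int(y-c)^{-2}d\pi(y)$ are holomorphic for ${\rm Im}\,c>0$, and they depend continuously on $\pi$, locally uniformly in $c$. None vanishes identically, since each is equivalent to $c^{-2}$ as $c\to i\infty$. By compactness there is an absolute $m_0>0$ such that each has modulus at least $2m_0$ on some circle $\Gamma$ as above.

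Choose $\Gamma$ for the law of $Y_0$, and put $a=(Y-c)^2$. If $\eta_0$ is small, then on $\Gamma$
$$\|a\|_{L^1}\le C,\qquad|a^{-1}|\le4,\qquad|\overline{a^{-1}}|\ge m_0,\qquad|\bar a|=\bigl|\|Y\|^2+c^2\bigr|\ge\tfrac14.$$
Let $\mathcal I\phi$ be the primitive of $\phi-\bar\phi$ with mean zero. On $C(\T_\vv)^2$ define
$$\mathcal T_\kappa(F,G)=\bigl(F-\bar F-\kappa^2\mathcal I(G/a)+\overline{aF},\ \ G-\bar G-\mathcal I(aF)+\overline{G/a}\bigr).$$
The operator $\mathcal T_0$ has a uniformly bounded inverse: one solves successively for $F-\bar F$, $\bar F$, $G-\bar G$ and $\bar G$. So the same holds for $\mathcal T_\kappa$ when $\kappa$ is below an absolute constant.

The equation $\mathcal T_\kappa(F,G)=(1,0)$ gives $F'=\kappa^2G/a$ and $G'=aF-1$, which is \eqref{Req}. The bounds follow because $a\in L^1$ and $a^{-1}\in L^2$ are Lipschitz in $(c,Y)$. Finally $F_c[Y_0]=(1+c^2)^{-1}+O(\kappa^2)$, and the residue of $(1+c^2)^{-1}$ at $i$ has modulus $1/2$.
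\end{proof}

From now on $L\ge L_0$. The next lemma says that a large shear flow amplifies the noise.

\begin{lem}\label{short}
Let $A=\|U(0)\|$, $\|u_0\|\le4A$ and $A^{-4/5}\le\tau\le A^{-7/10}$. Then, uniformly in such $u_0\in V$ and $\tau$,
$$\PP\Bigl(\int_0^\tau D^2dt\le\tau A^{1/8}\Bigr)\to0\qquad\hbox{as }A\to\infty.$$
\end{lem}
\begin{proof}
We work on this event. Discarding a set of vanishing probability, we also assume $\|u\|\le5A$ and $|\beta|\le1$ on $[0,\tau]$. Put $Z=\int\zeta^1dx_1$. Averaging the equation in $x_1$ gives
\begin{equation}\label{mean}
\pa_t(U-Z)=-\int v\,\pa_2\tilde u^1dx_1,\qquad\|\pa_t(U-Z)\|\lesssim D^2.
\end{equation}
So $Y(t)=(U-Z)/A$ stays within $\eta_0$ of $Y_0=Y(0)$. Define
$$\Phi(t)=\frac1{2\pi i}\oint_\Gamma e^{i\kappa Act}F_c[Y(t)]\,dc,$$
and let $\Phi^0$ be the same expression with $Y_0$ in place of $Y(t)$. Both have $H^1$ norm at most $Ce^{-\kappa At/2}$, and $\Phi^0$ is deterministic.

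Write $u=(\pa_2\psi,-\pa_1\psi)$ and $\hat f=\int fe^{-i\kappa x_1}dx_1$, and set
$$\cB_Q(\phi,F)=\int_{\T_\vv}(Q\phi'-Q'\phi)F'+\kappa^2Q\phi F.$$
Then $\int\hat\omega F=\cB_1(\hat\psi,F)$. Since $u\cdot\na\omega=U\pa_1\omega-vU''+\dive(\tilde u\tilde\omega)$, the vorticity equation and \eqref{tilde} give, for $F\in H^1$,
$$d\cB_1(\hat\psi,F)=\bigl(-i\kappa A\cB_Y(\hat\psi,F)+\langle\mathcal R,F\rangle\bigr)dt+\langle d\hat\xi,F\rangle,$$
with $\|\mathcal R\|_{H^{-1}}\lesssim D+D^2$. The remainder $\mathcal R$ contains the viscous term, the term $\dive(\tilde u\tilde\omega)$, and $\cB_Z$.

With $\phi=\hat\psi/(Y-c)\in H^1$, equation \eqref{Req} gives
$$\cB_{Y-c}(\hat\psi,F_c)=\int(Y-c)^2(\phi'F_c'+\kappa^2\phi F_c)=\kappa^2\int\frac{\hat\psi}{Y-c}.$$
This is holomorphic inside $\Gamma$. Therefore the terms of order $A$ in $d\cB_1(\hat\psi,\Phi)$ vanish by Cauchy's theorem. The term containing $\pa_tF_c[Y]$ is at most $C\|u\|\|\pa_tY\|\lesssim D^2$. Hence, with a pathwise Stieltjes integral,
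$$\Bigl|\cB_1(\hat\psi(0),\Phi^0(0))+\int_0^\tau\langle d\hat\xi,\Phi\rangle\Bigr|\lesssim Ae^{-\kappa A\tau/2}+\tau A^{1/8}\lesssim A^{-23/40}.$$
The function $\Phi-\Phi^0$ vanishes at $t=0$ and has total variation at most $C\int_0^\tau\|\pa_tY\|dt\lesssim A^{-1}$. Integrating by parts, we may thus replace $\Phi$ by $\Phi^0$.

Now $\int_0^\tau\langle d\hat\xi,\Phi^0\rangle$ is a complex Gaussian variable. The mode $(\kappa,0)$ alone contributes a positive constant times $\int_0^\tau|\int\Phi^0dx_2|^2dt$ to its variance. By \eqref{res} and $\|\pa_t\Phi^0\|\lesssim A$, this is at least $1/(CA)$. So the variable lies in a given disc of radius $CA^{-23/40}$ with probability $O(A^{-3/40})$.
\end{proof}

\subsection{A priori estimates and the invariant measure}
Put $\cD=\int_0^1D^2dt$ and $\cV(u)=1+\|u\|_V^2$.

\begin{lem}\label{diss}
There is $\theta\in(0,\frac12]$ such that $\PP(\cD\le\cV(u_0)^\theta)\to0$ as $\|u_0\|_V\to\infty$.
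\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{large}
\PP(\cD\le A^{1/10})\to0\qquad\hbox{as }A:=\|u_0\|\to\infty.
\end{equation}
By \eqref{en}, on this event we may also assume $|\|u\|^2-A^2|\le A^{3/2}$ and $|\beta|\le A^{1/10}$ on $[0,1]$. At some time $\|\tilde u\|\lesssim A^{1/20}$. By \eqref{mean}, it follows that
\begin{equation}\label{size}
A/2\le\|U(t)\|\le\|u(t)\|\le2A
\end{equation}
for all $t\le1$. Divide $[0,1]$ into intervals of length $\tau=1/\lceil A^{3/4}\rceil$. Call an interval quiet if \eqref{size} holds at its left endpoint and the integral of $D^2$ over it is at most $2\tau A^{1/10}$. On our event at least half of the intervals are quiet. By the Markov property and Lemma \ref{short}, each one is quiet with probability $o(1)$. Markov's inequality gives \eqref{large}.

Now let $X=\|u_0\|_V$ and let $\theta_1>0$ be small. If $\|u_0\|\ge X^{\theta_1}$, use \eqref{large}. Otherwise take $M=X^{2\theta_1}$. Then $\PP(\Omega_M')\to1$, and on $\Omega_M'$ Lemma \ref{nash} gives $\|u(1)\|_V\le X/2$. The martingale in \eqref{ens} is $O(X)$ in $L^2(\PP)$. So $\cD\ge X^2/4$ with probability tending to $1$.
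\end{proof}

\begin{lem}\label{lyap}
For every integer $p\ge1$,
\begin{equation}\label{drift}
P_1\cV^p\le\cV^p-\cV^{p-1}+C_p,\qquad P_n\cV^p\le\cV^p+C_pn.
\end{equation}
There is an invariant probability measure $\mu$ with $\int\cV^pd\mu<\infty$ for all $p$ and $\mu(C^\infty)=1$.
\end{lem}
\begin{proof}
Write $\cV_0=\cV(u_0)$. By \eqref{ens}, $0\le\cV(u(1))\le\cV_0+X$, where
$$X=C-2\min(\cD,\cV_0^\theta)+2\int_0^1(\omega,d\xi).$$
By \eqref{exp}, $\E|X|^j\le C_j\cV_0^{j/2}$. By Lemma \ref{diss}, $\E X\le C-\cV_0^\theta$. Expanding $(\cV_0+X)^p$ gives the first inequality, and the second follows.

By \eqref{drift} and \eqref{exp}, the time averages of the laws of the solution starting from $0$ have bounded moments of $\cV$. The balls $\BB_R$ are compact in $H$. By \eqref{lip}, $P_tf$ is continuous on them for the topology of $H$ whenever $f\in C_b(H)$. So any weak limit of these averages is invariant and has all moments. It is carried by $C^\infty$ by Theorem \ref{thm1}.
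\end{proof}

\subsection{Controllability and local contraction}
Let $H_l$ be the span of $e_l$ and $e_{-l}$.

\begin{lem}\label{sat}
Let $\cG$ be a linear space containing $H_k$ for all $k\in\cZ$. Suppose that $B(H_k,H_l)\subset\cG$ whenever $k\in\cZ$ and $H_l\subset\cG$. Then $\cG$ contains every $H_l$.
\end{lem}
\begin{proof}
In terms of vorticity, $B$ sends the pair $e^{ik\cdot x},e^{il\cdot x}$ to
$$\pm(k^\perp\cdot l)(|k|^{-2}-|l|^{-2})e^{i(k+l)\cdot x}.$$
So we may pass from $l$ to $l\pm k$ if $k$ and $l$ are not parallel and have different lengths. As $\kappa<1$, the mode $(\kappa,0)$ fills a whole row $\{l_2=n\}$, $n\ge1$, from any one of its points. Adding $(j\kappa,1)$ to a distant point of a row, we reach the next row. Subtracting it from the points of the first row, we reach at least one of $\pm(m\kappa,0)$ for every $m\ne0$.
\end{proof}

\begin{lem}\label{irr}
For all $R,r>0$, $\inf_{u_0\in\BB_R}\PP(\|u(1)\|_V<r)>0$.
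\end{lem}
\begin{proof}
We follow the method of \cite{AS}, in the scaling form of \cite{GHM}. Call a trigonometric polynomial $\phi\in H$ admissible if every smooth $u_0$ can be steered, by a continuous path and in arbitrarily short time, into any $C^\infty$ neighbourhood of $u_0+\phi$. By Lemma \ref{wp}(i), sums of admissible fields are admissible. So the set $\cG$ of those $\phi$ whose real multiples are all admissible is a linear space. Linear paths on short intervals show that $H_k\subset\cG$ for $k\in\cZ$.

Let $\phi\in\cG$, and let $u$ be the unforced solution with datum $u_0+\tau^{-1/2}\phi$. Then $z(t)=u(\tau t)-\tau^{-1/2}\phi$ solves
$$\pa_tz=-\tfrac12B(\phi,\phi)+\tau^{1/2}\bigl(\pa_1^2\phi-B(\phi,z)\bigr)+\tau\bigl(\pa_1^2z-\tfrac12B(z,z)\bigr).$$
The usual $H^m$ energy estimates bound $z$ on $[0,1]$ for small $\tau$. Hence $z(1)\to u_0-\frac12B(\phi,\phi)$ in $C^\infty$, and $-\frac12B(\phi,\phi)$ is admissible. Take $\phi=\phi_1+s\phi_2$ with $\phi_1\in H_k$, $\phi_2\in H_l$ and $s\in\R$. Since $B(\phi_i,\phi_i)=0$, the hypothesis of Lemma \ref{sat} holds.

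Thus any smooth datum can be steered into $\{\|u\|_V<r\}$ before time $1/2$. Without forcing it stays there, because the enstrophy does not increase. So $\PP(\|u(1/2)\|_V<r)$ is positive for smooth data, and it is lower semicontinuous on $C^\infty$. By Theorem \ref{thm1}, for $u_0\in\BB_R$ the state $u(1/2)$ lies in a fixed compact subset of $C^\infty$ with probability at least $1/2$. The Markov property finishes the proof.
\end{proof}

Write $S(u_0,\beta)=u(1)$. Let $\mathcal K$ be the space of Cameron-Martin paths on $[0,1]$ whose derivative is supported in $[\frac14,\frac12]$. Fix an orthonormal basis $(\mathsf h_i)$ of the Cameron-Martin space which contains a basis of $\mathcal K$. A \emph{control} is a finite sum $h(\beta)=\sum\phi_i(\beta)\mathsf h_i$, where $\mathsf h_i\in\mathcal K$ and each $\phi_i$ is a $C_c^\infty$ function of finitely many of the variables $\int\dot{\mathsf h}_j\cdot d\beta$. Controls are dense in $L^4(\PP;\mathcal K)$. A finite dimensional change of variables gives
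\begin{equation}\label{tv}
\|{\rm Law}(\beta+d\,h(\beta))-{\rm Law}(\beta)\|_{TV}\le C_hd,\qquad d\ge0.
\end{equation}

\begin{lem}\label{contr}
Given $R,\ep>0$, there are $\bar d>0$ and a finite set of controls with the following property. If $u_0,u_0'\in\BB_R$ and $d=\|u_0'-u_0\|\le\bar d$, then one of these controls satisfies
$$\E\|S(u_0',\beta+d\,h(\beta))-S(u_0,\beta)\|^{1/2}\le\ep d^{1/2}.$$
\end{lem}
\begin{proof}
Fix a sequence of controls which is dense in $L^4(\PP;\mathcal K)$. If the lemma fails, there are pairs $u_{0,n},u'_{0,n}\in\BB_R$, at distance $0<d_n\le1/n$, for which the first $n$ controls fail. We may assume that $u_{0,n}\to u_0\in\BB_R$ in $H$ and that $(u'_{0,n}-u_{0,n})/d_n\rightharpoonup w_0$. Let $u$ be the solution with datum $u_0$, and let $w$ solve \eqref{linz} with datum $w_0$. Write
$$w(\tfrac12)=\mathcal Jw_0+\mathcal Ah.$$
The random operators $\mathcal J$ and $\mathcal A:\mathcal K\to H$ have norm at most $\Lambda$.

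(1) Almost surely $\mathcal A^*$ is injective. This is the argument of \cite{MP}. By Theorem \ref{thm1}, $u-\zeta$ is $C^1$ on $[\frac14,\frac12]$ with values in $C^\infty$. Let $\mathcal A^*\phi=0$, and let $\phi(t)$ solve the adjoint equation with $\phi(\frac12)=\phi$. Let $\cG$ be the space of trigonometric polynomials $e\in H$ with $(\phi(t),e)=0$ on $[\frac14,\frac12]$. It contains $e_k$ for $k\in\cZ$. For $e\in\cG$, differentiation gives
$$0=\bigl(\phi(t),B(u-\zeta,e)-\pa_1^2e\bigr)+\sum_kq_k\beta_k(t)\bigl(\phi(t),B(e_k,e)\bigr).$$
All scalar products here are Lipschitz in $t$. For every path with Brownian quadratic covariations along dyadic partitions, the quadratic variation of the right side is $\sum_kq_k^2\int(\phi,B(e_k,e))^2dt$. Hence $B(e_k,e)\in\cG$, and Lemma \ref{sat} gives $\phi=0$.

By duality, $\mathcal A:L^4(\PP;\mathcal K)\to L^2(\PP;H)$ has dense range. So we can fix a control $h$ in our sequence for which $\E\|w(\frac12)\|^2$ is as small as we wish.

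(2) Passage to the limit. Let $u_n,u_n'$ be the solutions for $(u_{0,n},\beta)$ and $(u'_{0,n},\beta+d_nh)$. Put $w_n=(u_n'-u_n)/d_n$. By \eqref{lip}, $\|w_n\|_E\le C_h\Lambda_n$, where $\Lambda_n$ is the constant associated with $u_n$. For each path, $u_n$ and $u_n'$ are bounded in $E^1$ and tend to $u$ in $C([0,1];H)$. By the Aubin-Lions lemma and uniqueness for \eqref{linz}, $w_n\to w$ in $C([0,1];H^{-1})$.

By \eqref{Lw} and Lemma \ref{sub} for the drift $u_n$, the sequence $w_n$ is bounded in probability in $L^2(0,1;H^{s_0})$. So $\|w_n-w\|_{L^2(0,1;H)}$ tends to $0$ in probability, and also in mean, by the moment bounds on $\Lambda_n$. The control is inactive after time $1/2$. Using \eqref{lip} on $[t,1]$ for $t\ge1/2$, we obtain
$$\limsup_n\E\|w_n(1)\|^{1/2}\le C_R\bigl(\E\|w\|_{L^2(1/2,1;H)}\bigr)^{1/2}\le C_R\bigl(\E\|w(\tfrac12)\|^2\bigr)^{1/4},$$
where $C_R$ does not depend on $h$. For a suitable $h$ this is less than $\ep$, a contradiction.
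\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
By a coupling we mean a sequence $(u_n,u_n')$ whose two components are Markov chains with kernel $P_1$ for a common filtration $(\mathcal F_n)$. Put
$$d_n=\|u_n-u_n'\|,\qquad W_n=\cV(u_n)^3+\cV(u_n')^3.$$
Let $\Lambda_n\ge1$ be the constant in \eqref{lip} for the step from $u_n$ to $u_{n+1}$. By \eqref{exp} and \eqref{drift}, we can fix $R$ such that
\begin{equation}\label{out}
\E[W_{n+1}-W_n+\log\Lambda_n\,|\,\mathcal F_n]\le-1\qquad\hbox{if }(u_n,u_n')\notin\BB_R^2.
\end{equation}
The martingales $\cM_n$ below are sums of conditionally centered variables which, before centering, are bounded by $C+W_{j+1}+\log\Lambda_j$. By \eqref{exp}, \eqref{drift} and Burkholder's inequality, they satisfy
\begin{equation}\label{mart}
\E|\cM_n|^{2p}\le C_pW_0^{2p}n^{p+1}.
\end{equation}

(1) Returns. Suppose that $\BB_R^2$ is not visited during $[n,2n]$. Then \eqref{out} gives $0\le W_{2n}\le W_n-n+\cM_{2n}-\cM_n$, where $\cM$ is the martingale part of $W$. Hence, for any coupling,
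\begin{equation}\label{ret}
\PP(\hbox{no visit to $\BB_R^2$ during }[n,2n])\le C_pW_0^{2p}n^{1-p}.
\end{equation}

(2) One attempt. Apply Lemma \ref{contr} with a small $\ep$, and start from a pair in $\BB_R^2$ with $d_0\le d_*\le\min(1,\bar d^2)$. Outside $\BB_R^2$, use the same noise for both components and put $X_n=\log\Lambda_n$. Inside $\BB_R^2$, take the first suitable control $h$. By \eqref{tv}, we can couple two Brownian paths so that $\beta'=\beta+d_nh(\beta)$, except with probability $Cd_n$. In this case put
$$X_n=2\log\Bigl(\ep+d_n^{-1/2}\|S(u_n',\beta+d_nh)-S(u_n,\beta)\|^{1/2}\Bigr),$$
with $X_n=2\log\ep$ if $d_n=0$. Then $|X_n|\le C+\log\Lambda_n$, and $\E[X_n|\mathcal F_n]\le2\log(2\ep)$ by Jensen's inequality. We fix $\ep$ so small that, in both cases,
$$\E[W_{n+1}-W_n+X_n\,|\,\mathcal F_n]\le-1.$$

Let $\sigma$ be the first $n$ such that the paths failed to match in the step ending at $n$, or $d_n>d_*^{1/2}e^{-n/2}$. Before $\sigma$ we have $d_n\le\bar d$, so the rule makes sense. After $\sigma$ we use the same noise. If $\sigma=n$ and the paths matched, then
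$$\log d_n\le\log d_*+\sum_{j<n}X_j\le\log d_*+W_0-n+\cM_n,$$
where $\cM$ is a martingale stopped at $\sigma$. So $\cM_n\ge\frac12(n+|\log d_*|)-W_0$. For small $d_*$, \eqref{mart} gives
$$\PP(\sigma=n)\le Cd_*^{1/2}e^{-n/2}+C_pn^{p+1}(n+|\log d_*|)^{-2p}.$$
Fix $d_*$ so that $\PP(\sigma<\infty)\le1/2$.

From an arbitrary pair in $\BB_R^2$, first make one step with independent noises. By Lemma \ref{irr}, with probability bounded below it ends in $\BB_R^2$ at distance at most $d_*$. In that case continue as above, and otherwise set $\sigma=1$. We obtain $\alpha>0$ such that, uniformly on $\BB_R^2$ and for every $p$,
\begin{equation}\label{att}
\begin{gathered}
\PP(\sigma=\infty)\ge\alpha,\qquad\PP(n<\sigma<\infty)\le C_pn^{-p},\\
d_n\le Ce^{-n/2}\ \hbox{ on }\{\sigma=\infty\}.
\end{gathered}
\end{equation}

(3) Renewal. Let $\Theta_n$ be the supremum of $|P_mf(u)-P_mf(u')|$ over integers $m\ge n$, over $u,u'\in\BB_R$, and over $f$ as in the theorem. Let $T$ be the first visit to $\BB_R^2$ at or after $\sigma$. Given $p$, choose $\gamma\in(0,1)$ with $(1-\alpha)(1-\gamma)^{-p}<1$. By \eqref{ret} and \eqref{att},
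$$\PP(\sigma<\infty,\ T>\gamma n)\le Cn^{-p},\qquad\PP(T\le\gamma n)\le1-\alpha.$$
The strong Markov property at $T$ gives
$$\Theta_n\le(1-\alpha)\Theta_{n-\lfloor\gamma n\rfloor}+Cn^{-p}.$$
Multiplying by $n^p$ and taking the maximum over $n\le n_0$, we get $\Theta_n\le Cn^{-p}$ with $C$ independent of $n_0$.

For general $u,u'\in V$, use the same noise until the first visit to $\BB_R^2$. By \eqref{ret},
$$|P_nf(u)-P_nf(u')|\le C_p\bigl(\cV(u)+\cV(u')\bigr)^{N_p}n^{-p}.$$
Integrating in $u'$ against the measure $\mu$ of Lemma \ref{lyap} gives \eqref{mix} for integer times. The Markov property and \eqref{exp} extend it to all $t\ge1$. Dominated convergence then gives the uniqueness of $\mu$. It also gives the last assertion, because the solutions of Theorem \ref{thm1}(ii) belong to $V$ at time $1$. \qed

\subsection{Proof of Theorem \ref{thm3}}\label{last}
(i) We have $D\ge\kappa\|\pa_1u\|$. So \eqref{en} and \eqref{ens} give
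\begin{equation}\label{grow}
\kappa^2\,\E\|u(t)\|^2\ge\Sigma t-\|u_0\|_V^2.
\end{equation}
Suppose that $\mu$ is invariant, and start from $\mu$ conditioned on a ball $\BB_R$ of positive measure. The law of $u(t)$ is at most $\mu/\mu(\BB_R)$, so $\|u(t)\|^2/t\to0$ in probability. By \eqref{en}, $\E\|u(t)\|^4\lesssim(1+t)^2$. Hence $\E\|u(t)\|^2=o(t)$, which contradicts \eqref{grow}.

(ii) Here the noise terms in \eqref{en} and \eqref{ens} coincide. Thus $\|\omega\|^2-\|u\|^2$ decreases at the rate $2(D^2-\|\pa_1u\|^2)\ge0$. For a stationary solution it must be constant, so $\tilde u\in H_{(1,0)}$ and $\tilde u^1=0$. The identity in \eqref{mean}, which holds for every $L$, gives $U(t)=U(0)+\int\zeta^1(t)\,dx_1$. This is a nontrivial Brownian motion, which is not stationary. \qed

\end{document}
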